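\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cK}{\mathcal K}
\newcommand{\NP}{\operatorname{NP}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Linear bounds in the Gouv\^ea--Mazur problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Wan, the $U_p$-slopes up to $h$ depend only on the weight modulo $(p-1)p^m$, with $m$ quadratic in $h$. It is an open question whether $m$ can be taken linear. For every prime and every tame level, we prove a linear bound at all weights except those extremely close $p$-adically to a weight $k_0=O(h)$. At these we lose a factor bounded by the number of eigenforms of weight $k_0$ that violate Gouv\^ea's slope bound by a wide margin, and also by $\log h$. A weak form of Gouv\^ea's bound therefore implies the linear bound in general. We do not prove that weak form.
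\end{abstract}

\section{Introduction}

In what follows $p$ is any prime, $2$ and $3$ included, and $v$ is the valuation on $\mathbb C_p$ with $v(p)=1$. We fix a level $N$ prime to $p$. We also fix a multiple $M$ of $N$ which is prime to $p$ and divisible by a prime congruent to $-1$ modulo $24p$. Weights $k$ are even and positive. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $p$ and $M$, and $C$ may change from line to line. We write $y_+=\max(y,0)$ and $q_r=(p-1)p^r$.

Let $d(k,\alpha)$ be the number of eigenvalues of $U_p$ on $S_k(\Gamma_0(Np))$ of valuation $\alpha$. We say that the slopes up to $h$ are \emph{stable modulo $p^m$ at $k$} if $d(k_1,\alpha)=d(k_2,\alpha)$ whenever
\[ k_1\equiv k_2\equiv k \pmod{q_m},\qquad \alpha\le h,\qquad \alpha<\min(k_1,k_2)-1 .\]
Gouv\^ea and Mazur \cite{GM92} conjectured that $m\ge\alpha$ suffices for this equality when $k_1,k_2\ge2\alpha+2$. Coleman \cite{Col97} proved that some $m$ suffices, and Wan made this quantitative.

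\begin{theorem}[\cite{Wan98}] Let $p\ge5$. The slopes up to $h\ge1$ are stable modulo $p^m$ at every weight if $m\ge Ch^2$.
\end{theorem}

The original conjecture was disproved by Buzzard and Calegari \cite{BC04}, with $p=59$ and $N=1$. What remains of it is the question whether Wan's bound can be made linear in $h$. The proof of the ghost conjecture of Bergdall and Pollack \cite{BP19} answers this for certain residual representations.

\begin{theorem}[\cite{LTXZ}; see also \cite{Ren}] Let $p\ge11$, and localise at an absolutely irreducible $\bar\rho$ which is reducible and very generic at $p$. Then the slopes up to $m-4$ are stable modulo $p^m$.
\end{theorem}

For recent work beyond the very generic case, and on how slopes vary with $\bar\rho$, see \cite{Wang26} and \cite{BP26}. In general the ghost series does not give the slopes.

We relate the question, for all $p$ and $N$, to another one. Gouv\^ea \cite{Gou01} observed that the slopes of $T_p$ in weight $k$ are nearly always at most $(k-1)/(p+1)$, and that the exceptions he found exceed this only slightly (see also \cite{Buz05}). Let $J(k)$ be the number of eigenvalues $a_p$ of $T_p$ on $S_k(\Gamma_0(M))$, with multiplicity, such that
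\[ v(a_p)>\frac{k-1}{p+1}+\frac{k}{(\log k)^2}. \]

\begin{mainthm} There is a constant $C$ with the following property. For a weight $k$ and $h\ge2$, put
\[ \mu(k,h)=1+\max_{k_0}\ \min\bigl(J(k_0),\log h\bigr), \]
where $k_0$ runs over the weights $k_0\le Ch$ with $k_0\equiv k\pmod{p-1}$ and $v(k-k_0)\ge h/\log h$, and an empty maximum is $0$. Then the slopes up to $h$ are stable modulo $p^m$ at $k$ for all $m\ge Ch\,\mu(k,h)$.
\end{mainthm}

Thus the bound is unconditionally linear outside $O(h)$ discs of radius $p^{-h/\log h}$, and it is linear everywhere if $J$ is bounded. We have not been able to bound $J$. The theorem therefore falls short of a complete answer: inside those discs our unconditional bound is $Ch\log h$.

Here is an outline. As in \cite{Wan98}, we bound a Newton polygon from below on a disc of weights and from above at its centre. The difference between the two bounds controls $m$, so it must be made linear in $h$. The coefficients of the characteristic series of $U_p$ are sums of principal minors. We bound these minors on small discs and locate many of their zeros. This gives the lower bound, and an Atkin--Lehner computation shows that it is essentially attained in one weight for each range of coefficients.

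The main work is to carry this equality over to the given weight. Usually continuity is enough. Near a fixed integer, a pole lies as close to the two weights as they are to each other. There we restrict the series to a rational curve through two Steinberg points, on which the pole disappears, and apply a quantitative form of Liouville's theorem.

Several ingredients come from elsewhere. Partial modular symbols are taken from \cite{DD06,BD15}; they are also used to estimate determinants of Hecke operators in \cite{arX26}. The exponents $T_n(K)$ below follow the pattern of the ghost multiplicities of \cite{BP19}. The corank argument of Lemma \ref{zeros} and the near-Steinberg interval of Section 5 are due to Liu, Truong, Xiao and Zhao \cite{LTXZ}. Lemma \ref{hodge} is an analogue on small discs of the estimate of Liu, Wan and Xiao \cite{LWX17}, who also used Atkin--Lehner theory to see that such an estimate is sharp. Its proof, in the Appendix, uses Berthelot's partial divided powers \cite{Ber96}.

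\section{Partial modular symbols}

Let $\Gamma=\Gamma_0(M)$ and $\Gamma'=\Gamma_0(Mp)$, viewed in $\mathrm{PGL}_2(\Q)$. Let $w=\mat{pa}{b}{Mpc}{pd}$ be an integral matrix of determinant $p$, and let $\Gamma^+=\langle\Gamma',w\rangle$. An elliptic element of $\Gamma$ or $\Gamma^+$ would have discriminant $-3$, $-4$ or $-4p$, and would be triangular modulo $M$. Our choice of $M$ excludes this, so the three groups are free.

Let $\Delta$ be the group of divisors of degree zero on $\Gamma\infty$, the set of cusps with denominator divisible by $M$. This set is a single orbit for both $G=\Gamma$ and $G=\Gamma^+$, and it omits the cusp $0$. Hence $G$ is the free product of the stabiliser of $\infty$ and a free group on $-\chi(G)$ generators $\gamma_i$. The divisors $(\gamma_i\infty)-(\infty)$ then form a $\Z[G]$-basis of $\Delta$. So $\Delta$ is free over $\Gamma$, $\Gamma'$ and $\Gamma^+$, of respective ranks
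\[ t_0=-\chi(\Gamma),\qquad t=(p+1)t_0,\qquad t/2. \]

We index weights by the odd integer $K=k-1$. Let $V_K$ be the polynomials over $\Z_p$ of degree less than $K$, with the right action
\begin{equation}\label{action}
\bigl(f|\mat abcd\bigr)(z)=(cz+d)^{K-1}f\Bigl(\frac{az+b}{cz+d}\Bigr).
\end{equation}
On $\mathcal M_K=V_K\otimes_{\Gamma'}\Delta$ define
\[ W(f\otimes\delta)=f|w\otimes w^{-1}\delta,\qquad \Tr(f\otimes\delta)=\sum_{\gamma\in\Gamma/\Gamma'}f|\gamma\otimes\gamma^{-1}\delta, \]
and put $U=W(\Tr-1)$. This is the Hecke operator of the double coset $\Gamma w\setminus\Gamma'w=\Gamma'\mat p001\Gamma'$. That coset lies in the set $\Sigma$ of matrices $\mat abcd$ over $\Z_p$ with $p\mid a$, $p\mid c$ and $p\nmid d$.

An \emph{index} is a pair $\omega=(i,\sigma)$ with $i\ge0$ and $\sigma\in\Z/t\Z$. Its degree is $\deg\omega=i$, and it labels the monomial $z^i$ in the $\sigma$th copy of $V_K$. When $K$ is given and $i<K$, we put $\omega^*=(K-1-i,\sigma+t/2)$.

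\begin{proposition}\label{model} There are isomorphisms $\mathcal M_K\cong V_K^t$ with the following properties.
\begin{enumerate}
\item[(a)] $U$ is given by a $t\times t$ matrix over $\Z[\Sigma]$ which is independent of $K$.
\item[(b)] $W$ sends the basis vector $\omega$ to a multiple of $\omega^*$, and $U+W$ has rank $t_0K$.
\item[(c)] $v(\det U)=tK(K-1)/2+t_0K$, and all slopes of $U$ are at most $K$.
\item[(d)] The kernels of $U\pm p^{(K-1)/2}$ both have rank at least $(t/2-t_0)K$.
\item[(e)] The characteristic polynomial of $U$ is the square of that of $U_p$ on $S_{K+1}(\Gamma_0(Mp))$, times a polynomial of degree $O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof} Let $\delta_1,\dots,\delta_{t/2}$ be a $\Z[\Gamma^+]$-basis of $\Delta$. Write $w=w_0\iota$, where $w_0=\mat01p0$ and $\iota$ lies in the Iwahori subgroup. Embed the copies $\sigma$ and $\sigma+t/2$ of $V_K$ by $f\mapsto f\otimes\delta_\sigma$ and $f\mapsto f|\iota\otimes w^{-1}\delta_\sigma$. Since $\Sigma$ is stable under the Iwahori subgroup on both sides, (a) holds. We have $W^2=p^{K-1}$, so $W$ exchanges the two copies through $z^i|w_0=(pz)^{K-1-i}$.

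The operator $\Tr/(p+1)$ is an idempotent with image $(V_K\otimes_\Gamma\Delta)[1/p]$, of dimension $t_0K$. This gives (b) and the determinant in (c). The bound on the slopes holds because $p^KU^{-1}=(\Tr-p)W$ is integral. Both eigenspaces of $W$ have dimension $tK/2$, so (b) implies (d).

The image of $H_1(\Gamma',V_K)$ in the homology relative to all cusps factors through $\mathcal M_K$. By Eichler--Shimura, two copies of the cusp forms thus occur as a subquotient. Their total dimension is $tK+O(1)$, which proves (e).
\end{proof}

For an odd integer $a$ and an integer $r\ge6$, let
\[ \D(a,r)=\{\kappa\in\mathbb C_p:v(\kappa-a)\ge r\},\qquad \cK(a,r)=\{K\ge1:K\equiv a\bmod q_r\}. \]
Replace $K$ by $\kappa\in\D(a,r)$ in \eqref{action}, with $d^{\kappa-1}=d^{a-1}\exp((\kappa-a)\log d)$. Then (a) defines an infinite matrix $U(\kappa)$, with rows and columns labelled by the indices, whose entries are analytic on $\D(a,r)$. For a finite set $\xi$ of indices, let $U_\xi$ be the corresponding principal minor and let $\deg\xi=\sum_{\omega\in\xi}\deg\omega$. Put $\lambda_r(i)=i-\lfloor i/p^{r+1}\rfloor$.

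\begin{lemma}\label{hodge} On $\D(a,r)$ we have
\[ v(U_\xi)\ \ge\ \sum_{\omega\in\xi}\lambda_r(\deg\omega)-p^{-r}\Bigl(\deg\xi-\min_{|\eta|=|\xi|}\deg\eta\Bigr)\ \ge\ (1-2p^{-r})\deg\xi. \]
\end{lemma}

The proof is in the Appendix. It follows that
\[ P(\kappa,X)=\det(1-XU(\kappa))=\sum_{e\ge0}c_e(\kappa)X^e,\qquad c_e=(-1)^e\sum_{|\xi|=e}U_\xi, \]
is entire in $X$. We write $\NP_\kappa$ for its Newton polygon. For $K\in\cK(a,r)$, the matrix $U(K)$ preserves $\mathcal M_K$, and its rows of degree $i$ are divisible by $p^i$. So the slopes of $P(K,X)$ are those on $\mathcal M_K$, together with slopes at least $K$.

\section{Principal minors}

In this section we fix a disc $\D=\D(a,r)$, the set $\cK=\cK(a,r)$ and an integer $n\ge0$. All constants are independent of $a$, $r$ and $n$.

We compare each $\xi$ with the set $\xi_n$ of the $tn$ indices of degree less than $n$. Call $\omega$ \emph{moved} if it lies in exactly one of $\xi$ and $\xi_n$, and put $E(\omega)=|\deg\omega+\frac12-n|$. Let $R=R(\xi)$ be the number of moved indices, and let
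\[ E=E(\xi)=\sum_{\omega\text{ moved}}E(\omega),\qquad j=j(\xi)=|\xi|-tn. \]
At most $2t$ indices share a value of $E(\omega)$. Hence
\begin{equation}\label{energy}
\deg\xi=\deg\xi_n+j(n-\tfrac12)+E,\qquad j^2\le R^2\le4tE .
\end{equation}

\begin{definition} For real $y\ge0$ put
\[ T_y(K)=t_0\min\bigl((p+1)y-K,\ pK-(p+1)y\bigr)_+ .\]
Define $\epsilon_n(K)$ and $\ell_\xi(K)$ as follows.
\begin{enumerate}
\item[1)] If $2n\le K<(p+1)n$, then $\epsilon_n(K)=1$, and $\ell_\xi(K)$ counts the $\omega\in\xi$ with $\deg\omega\ge K$ or $\omega^*\in\xi$.
\item[2)] If $(1+1/p)n\le K<2n$, then $\epsilon_n(K)=-1$, and $\ell_\xi(K)$ counts the $\omega\notin\xi$ with $\deg\omega<K$ and $\omega^*\notin\xi$.
\item[3)] Otherwise $\epsilon_n(K)=\ell_\xi(K)=0$. In this case $T_n(K)=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{zeros} Let $K\in\cK$ and $\ell=\ell_\xi(K)$.
\begin{enumerate}
\item[(a)] $\ord_KU_\xi\ge T_n(K)+j\epsilon_n(K)-\ell$.
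\item[(b)] $\ell$ is at most twice the number of moved $\omega$ with $E(\omega)\ge|K/2-n|$.
\item[(c)] $E\ge\ell\,|K/2-n|+(R-\ell)_+^2/4t$.
\end{enumerate}
\end{lemma}

\begin{proof} Case 3) is clear. Consider the columns $\omega\in\xi$ with $\deg\omega<K$ and $\omega^*\notin\xi$. There are $|\xi|-\ell$ of them in case 1), and at least $tK-|\xi|-\ell$ in case 2). The operator $W$ contributes nothing to these columns in the rows $\xi$. By Proposition \ref{model}(b) they span a space of dimension at most $t_0K$. A determinant vanishes to order at least the corank, and (a) follows.

In case 1), the indices counted by $\ell$ are single indices of degree at least $K$, and pairs $\{\omega,\omega^*\}$ on which $\deg+\frac12$ has mean $K/2$. Each single index or pair contains an index with $\deg\omega+\frac12\ge K/2$, which is moved. This gives (b). The sum of $\deg\omega+\frac12-n$ over the counted indices is at least $\ell(K/2-n)$, and only moved ones contribute positively. At least $R-\ell$ other indices are moved, and (c) follows as in \eqref{energy}. Case 2) is the same, with $n-\deg\omega-\frac12$.
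\end{proof}

We divide out the expected size and the expected zeros. Put
\[ g_r=p^{\,t\sum_{i<n}\lambda_r(i)}\prod_{K\in\cK}\Bigl(\frac{\kappa-K}{p^r}\Bigr)^{T_n(K)},\qquad \varphi_r=p^{\lambda_r(n)}\prod_{K\in\cK}\Bigl(\frac{\kappa-K}{p^r}\Bigr)^{\epsilon_n(K)}, \]
and $\psi_\xi=U_\xi/(g_r\varphi_r^{\,j})$. With $\tau=X\varphi_r(\kappa)$, we define
\[ \Psi(\kappa,\tau)=\frac{P(\kappa,X)}{g_r(\kappa)X^{tn}}=\sum_\xi(-1)^{|\xi|}\psi_\xi(\kappa)\tau^{j(\xi)}=\sum_j\Psi_j(\kappa)\tau^j. \]
Thus $c_{tn+j}=g_r\varphi_r^{\,j}\Psi_j$.

\begin{proposition}\label{bound} The function $\psi_\xi$ is meromorphic on $\D$. It can have a pole only at a $K\in\cK$ with $\ell_\xi(K)>0$, and such a $K$ satisfies $|K-2n|\le2E$. Suppose that $A\ge1$ and that $v(\kappa-K)-r\le A+|K-2n|/8$ for all such $K$. Then, for a constant $C_1$,
\[ v(\psi_\xi(\kappa))\ge E/4-C_1A^2. \]
\end{proposition}

\begin{proof} The statements about poles follow from Lemma \ref{zeros}. For moved $\omega$ we have $|\lambda_r(\deg\omega)-\lambda_r(n)|\ge(1-p^{-r})E(\omega)-2$, and $\lambda_r$ is nondecreasing. By \eqref{energy}, $\deg\xi-\deg\eta\le E$ whenever $|\eta|=|\xi|$. Each factor $(\kappa-K)/p^r$ has Gauss norm $1$ on $\D$. So Lemmas \ref{hodge} and \ref{zeros}(a) give
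\begin{equation}\label{basic}
v(\psi_\xi(\kappa))\ge(1-2p^{-r})E-2R-\sum_{K\in\cK}\ell_\xi(K)\bigl(v(\kappa-K)-r\bigr).
\end{equation}

Let $\cK'\subset\cK$. Let $\Lambda(y)$ be the maximum of $v(\kappa-K)-r$ over the $K\in\cK'$ with $|K-2n|\le y$, or $0$ if there are none. If it is attained at $K'$, the other $K$ satisfy $v(\kappa-K)\le v(K'-K)$. So the sum of $v(\kappa-K)-r$ over all these $K$ is at most
\[ \Lambda(y)+\sum_{l>r}2y/q_l\le\Lambda(y)+2yp^{-r}. \]
By Lemma \ref{zeros}(b),
\begin{equation}\label{loss}
\sum_{K\in\cK'}\ell_\xi(K)\bigl(v(\kappa-K)-r\bigr)\le8p^{-r}E+2\sum_{\omega\text{ moved}}\Lambda(2E(\omega)).
\end{equation}
Take $\cK'=\{K:\ell_\xi(K)>0\}$. As $p^r\ge64$, we obtain $v(\psi_\xi(\kappa))\ge E/3-(2A+2)R$. Now use $R^2\le4tE$.
\end{proof}

The next lemma says that the normalisation depends little on the disc, and that it is sharp in the weight $\kappa=n$.

\begin{lemma}\label{sharp}\leavevmode
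\begin{enumerate}
\item[(a)] Let $r'\ge r$. On $\D(a,r')$, the functions $g_r/g_{r'}$ and $\varphi_r/\varphi_{r'}$ have constant valuations, which are $O(p^{r'})$ and $O(r')$ respectively.
\item[(b)] Suppose $n\in\cK$, and let $\|n\|$ be the distance from $n$ to $q_{r+1}\Z$. There is an integer $s=O(1)$ such that $\min_j\bigl(v(\Psi_j(n))+js\bigr)=O(1+\|n\|)$.
\end{enumerate}
\end{lemma}

\begin{proof} For an integer $Q\ge1$ put
\[ S(Q)=\sum_{i<n}\lfloor i/Q\rfloor=\sum_{y\ge1}(n-Qy)_+=\frac{n^2}{2Q}-\frac n2+O\bigl(\operatorname{dist}(n,Q\Z)\bigr). \]

(a) It suffices to take $r'=r+1$ and to get the bounds $O(p^r)$ and $O(1)$. Summing over $K\in\cK(a,r+1)$, the two valuations are
\[ \sum_KT_n(K)-t\bigl(S(p^{r+1})-S(p^{r+2})\bigr)\quad\text{and}\quad\sum_K\epsilon_n(K)-\bigl(\lambda_{r+1}(n)-\lambda_r(n)\bigr). \]
The function $T_n$ is piecewise linear with three corners, and has integral $t(p-1)^2n^2/2p$. By the trapezoidal rule, the first sum is $t(p-1)n^2/2p^{r+2}+O(p^r)$. So is the term subtracted from it. Both terms of the second difference are $(p-1)n/p^{r+2}+O(1)$.

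(b) For $y>0$ we have $T_n(n+y)/t_0=(pn-y)_+-(p+1)(n-y)_++(n-py)_+$. Therefore
\begin{align*}
\sum_{K\in\cK}T_n(K)\bigl(v(n-K)-r\bigr)&=t_0\sum_{l>r}\bigl(pS(q_{l-1})-(p+1)S(q_l)+S(q_{l+1})\bigr)\\
&=t_0\bigl(pS(q_r)-S(q_{r+1})\bigr).
\end{align*}
Adding $t\sum_{i<n}\lambda_r(i)=tn(n-1)/2-tS(p^{r+1})$, we find
\[ v(g_r(n))=tn(n-1)/2+t_0n+O(1+\|n\|). \]
In the same way, with $n_l=\lceil n/q_l\rceil$,
\[ v(\varphi_r(n))=\lambda_r(n)+\sum_{l>r}(n_{l-1}-2n_l+n_{l+1})=\lambda_r(n)+n_r-n_{r+1}=n+O(1). \]
The slopes of $P(n,X)$ on $\mathcal M_n$ are at most $n$, and the others are at least $n$. Hence $\min_j\bigl(v(c_{tn+j}(n))-jn\bigr)=v(\det U|\mathcal M_n)$. Take $s=v(\varphi_r(n))-n$ and apply Proposition \ref{model}(c).
\end{proof}

\section{Coefficients of the expected size}

Let $\kappa_0$ be an odd positive integer, let $x$ be large, and let $\bar r$ be least with $p^{\bar r}>(p+1)x$. At most one integer $K^*\in[1,(p+1)x]$ is congruent to $\kappa_0$ modulo $q_{\bar r+1}$. If it exists, put $\delta=v(\kappa_0-K^*)\in(\bar r,\infty]$. Call $y\in[1,x]$ \emph{admissible} if $K^*$ does not exist, or if
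\[ y\le\frac{K^*}{p+1},\qquad\text{or}\qquad y>\frac{pK^*}{p+1},\qquad\text{or}\qquad |y-K^*/2|\ge\delta+C_0\sqrt x. \]
The constant $C_0$ is fixed in Lemma \ref{far}. Our aim in this section is the following.

\begin{proposition}\label{key} Let $x\ge C$. Every interval of admissible numbers of length $C\log x$ contains an integer $n$ such that, for some $r\le C$ and some $|j|\le C$, the function $\Psi_j$ attached to $n$ and $\D(\kappa_0,r)$ satisfies $v(\Psi_j(\kappa_0))\le C$.
\end{proposition}

We first dispose of the pole at $K^*$, and then choose $n$ so as to control the other poles.

\begin{lemma}\label{far} Let $C_0$ and $x$ be large, $n$ admissible and $p^r\le\sqrt x$. If $\ell_\xi(K^*)>0$, then $v(\psi_\xi(\kappa_0))\ge\sqrt x+R\log x$.
\end{lemma}

\begin{proof} Put $\ell=\ell_\xi(K^*)$, $y=|K^*/2-n|=O(x)$ and $E'=E-\ell y$. Then $y\ge\delta+C_0\sqrt x$. By Lemma \ref{zeros}(c), $E'\ge0$ and $R\le\ell+C\sqrt{E'}$. Choose $r'$ with $\sqrt x\le p^{r'}<p\sqrt x$. On $\D(\kappa_0,r')$, apply \eqref{basic}, and apply \eqref{loss} to the $K\ne K^*$ with $\ell_\xi(K)>0$, for which $\Lambda\le\bar r$. Returning to $r$ by Lemma \ref{sharp}(a), we get
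\begin{align*}
v(\psi_\xi(\kappa_0))-R\log x&\ge(1-10/\sqrt x)E-\ell\delta-CR\log x-C\sqrt x\\
&\ge\ell\bigl(y-\delta-C\sqrt x\bigr)+E'/2-C\sqrt{E'}\log x-C\sqrt x .
\end{align*}
This is at least $\sqrt x$ when $C_0$ is large.
\end{proof}

\begin{lemma}\label{select} There is an integer $c$, and for each $L$ a constant $C_L$, with the following property. Every interval in $[1,x]$ of length $C_L\log x$ contains an integer $n$, in any prescribed class modulo $q_L$, such that
\[ v(\kappa-K)\le L+c+|K-2n|/16 \]
for $\kappa\in\{\kappa_0,n\}$ and all $K\equiv\kappa\pmod{p-1}$ with $\epsilon_n(K)\ne0$. The case $\kappa=\kappa_0$, $K=K^*$ is excluded.
\end{lemma}

\begin{proof} Suppose the inequality fails, and put $l=v(\kappa-K)$ and $b=K-2n$. Then $L+c<l\le\bar r$ and $|b|<16(l-L-c)$. Moreover $2n+b\equiv\kappa_0$ or $n+b\equiv0$ modulo $q_l$. In an interval of length $Y$, the $l$ with $q_l\le Y$ exclude at most $\sum_{l>L+c}192(l-L-c)Y/q_l$ integers. This is at most $Y/4q_L$ for a suitable $c$. For the other $l$ the congruence holds modulo the least $q_l$ exceeding $Y$, so together they exclude $O(\bar r)$ integers. There are at least $Y/q_L-1$ candidates.
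\end{proof}

The group $\varprojlim\Z/q_l\Z$ is compact. So it is enough to prove Proposition \ref{key} for $\kappa_0$ in a neighbourhood of a given limit $\kappa_\infty$ of odd integers, with constants depending on $\kappa_\infty$.

\begin{lemma} Proposition \ref{key} holds near $\kappa_\infty$ if $\kappa_\infty\notin\Z$.
\end{lemma}

\begin{proof} Take $r=6$. For an integer $A\ge6$ put $L=C_3A^2$, with $C_3$ a large integer independent of $A$. Let $a_A$ be a residue of $\kappa_\infty$ modulo $q_A$ of least absolute value. If $|a_A|\le16(L+c)$ for all large $A$, then $a_A$ is eventually constant and $\kappa_\infty\in\Z$. So we can fix $A$ with $|a_A|>16(L+c)$.

Let $\kappa_0\equiv n\equiv\kappa_\infty\pmod{q_L}$, with $n$ given by Lemma \ref{select}. For $K\in\cK$,
\begin{equation}\label{gap}
K\equiv\kappa_0\pmod{q_A}\quad\text{implies}\quad|K-2n|>16(L+c),
\end{equation}
because $K-2n\equiv-a_A$. So the hypothesis of Proposition \ref{bound} holds with this $A$ at $\kappa=n$. It also holds at $\kappa=\kappa_0$, except for the terms covered by Lemma \ref{far}.

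By Lemma \ref{sharp}(b), some $j$ satisfies $v(\Psi_j(n))\le C(1+|j|)$. On the other hand $v(\Psi_j(n))\ge j^2/16t-C_1A^2$. Hence $|j|\le C_2A$ and $v(\Psi_j(n))\le C_2A$, with $C_2$ independent of $A$. Put $E_0=4(C_1A^2+C_2A)$; we take $C_3$ so large that $L\ge E_0+A$.

Terms with $E>E_0$ have valuation greater than $C_2A$ at both $n$ and $\kappa_0$. By \eqref{gap}, a term with $E\le E_0$ is analytic on $\D(\kappa_0,A)$, and it has valuation at least $-C_1A^2$ there. So
\[ v(\psi_\xi(\kappa_0)-\psi_\xi(n))\ge L-A-C_1A^2>C_2A. \]
Thus $v(\Psi_j(\kappa_0))=v(\Psi_j(n))$.
\end{proof}

\begin{lemma} Proposition \ref{key} holds near every odd integer $a$.
\end{lemma}

\begin{proof} We choose large parameters $\rho$, $E_0$, $L$, $x$, in this order. In this proof $C$ and $O(\cdot)$ may depend on $a$ but not on these parameters. Let $r=L-\rho$ and $\kappa_0\equiv a\pmod{q_{L+2}}$. By Lemma \ref{select}, take $n=a+\nu$ with $\nu\equiv q_L\pmod{q_{L+1}}$. Then $\nu>0$ and $v(\nu)=L$.

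\emph{Step 1: coordinates.} Put $\zeta=(\kappa-a)/\nu$, so that $\D(a,r)$ is the disc $v(\zeta)\ge-\rho$. The weight $n$ has $\zeta=1$, and $\kappa_0$ has $\zeta=\zeta_0$ with $v(\zeta_0)\ge2$. The points $\zeta_1=1+1/p$, $\zeta_2=2$ and $\zeta_3=p+1$ are the elements
\[ K_1=(1+1/p)n-a/p,\qquad K_2=2n-a,\qquad K_3=(p+1)n-pa \]
of $\cK$. Write $\epsilon_i=\epsilon_n(K_i)$ and $T_i=T_n(K_i)$. Checking the two signs of $a$ gives
\[ \epsilon_1+\epsilon_2+\epsilon_3=0,\qquad T_1+T_2+T_3=t_0(p-1)n,\qquad T_1,T_3=O(1). \]

Write $\varphi_r=\varphi^\flat\prod_i(\zeta-\zeta_i)^{\epsilon_i}$. Then $\varphi^\flat$ is $\varphi_r$ with its three factors at the $K_i$ removed. The remaining factors have exponent $1$ for $K_2<K<K_3$ and $-1$ for $K_1<K<K_2$. Hence
\[ v(\varphi^\flat(K_2))=\lambda_r(n)+\sum_{l>r}\bigl(\lceil\nu/p^l\rceil-\lceil\nu/p^{l+1}\rceil\bigr)=n+O(1). \]
So $\tau_*=p^{-(K_2-1)/2}\varphi^\flat(K_2)$ has valuation $O(1)$.

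\emph{Step 2: a rational curve.} For $b\in\mathbb C_p^\times$ and $u\in\mathbb P^1$ put
\[ \zeta(u)=2+\frac{(p-1)(u^2-1)}{(u-pb)(u-1/b)},\qquad \tau(u)=\tau_*u\prod_i(\zeta(u)-\zeta_i)^{\epsilon_i}. \]
Let $\kappa(u)=a+\nu\zeta(u)$. The corresponding value of $X$ is $X(u)=\tau_*u/\varphi^\flat(\kappa(u))$. We have
\[ \zeta(0)=\zeta_1,\quad\zeta(\pm1)=\zeta_2,\quad\zeta(\infty)=\zeta_3,\quad\zeta(b)=1,\quad X(\pm1)=\pm p^{-(K_2-1)/2}. \]

Since $\|n\|\le|a|$, Lemma \ref{sharp}(b) lets us choose $v(b)=O(1)$ so that
\begin{equation}\label{atb}
v\bigl(\Psi(n,\tau(b))\bigr)\le C
\end{equation}
for $b$ outside finitely many residue classes of its circle. Avoiding finitely many more, we may assume that $0,1,-1,b,pb,1/b$ are at mutual distances at least $p^{-C}$.

Choose $u_0$ with $\zeta(u_0)=\zeta_0$. It is a root of
\[ (\zeta_0-2)(u-pb)(u-1/b)-(p-1)(u^2-1). \]
This polynomial has bounded coefficients, and its outer coefficients are units. Its values at $\pm1$, $pb$ and $1/b$ have valuation $O(1)$. So $v(u_0)=O(1)$, and $u_0$ is at distance at least $p^{-C}$ from these four points.

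The region $\Omega=\{u:v(\zeta(u))\ge-\rho\}$ is $\mathbb P^1$ minus two open discs of radii $p^{-\rho+O(1)}$, centred at $pb$ and $1/b$. Put $a'=(t/2-t_0)a=t_0(p-1)a/2$ and
\[ \Theta(u)=u^{t_0a}(u^2-1)^{a'}\Bigl(\frac{\zeta-\zeta_1}{\zeta-\zeta_2}\Bigr)^{T_1}\Bigl(\frac{\zeta-\zeta_3}{\zeta-\zeta_2}\Bigr)^{T_3}. \]
At $b$, at $u_0$ and on the two boundary circles of $\Omega$, both $\tau$ and $\Theta$ have valuation $O(1)$. Let $F_\xi=(-1)^{|\xi|}\psi_\xi(\kappa(u))\tau(u)^j\Theta(u)$ and $F=\sum_\xi F_\xi$. Up to a factor which is independent of $\xi$, and is regular and nonzero at $0,\pm1,\infty$, the function $F_\xi$ equals
\begin{equation}\label{Fxi}
(-1)^{|\xi|}U_\xi(\kappa(u))X(u)^j\,\frac{u^{t_0a}(u^2-1)^{a'}}{(\zeta(u)-2)^{t_0(p-1)n}} .
\end{equation}

\emph{Step 3: poles.} Let $E\le E_0$. For $L$ large, $K_2$ is the only possible pole of $\psi_\xi$ on $\D(a,r)$. All moved indices have degree within $E_0+1$ of $n$. So the count of columns in the proof of Lemma \ref{zeros} gives
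\begin{align*}
\ord_{K_3}U_\xi&\ge|\xi|-t_0K_3=j+pt_0a,\\
\ord_{K_1}U_\xi&\ge tK_1-|\xi|-t_0K_1=-j-t_0a .
\end{align*}
Since $t_0a+2a'=pt_0a$, formula \eqref{Fxi} shows that $F_\xi$ is regular at $\infty$ and at $0$. Thus $F_0=\sum_{E\le E_0}F_\xi$ is meromorphic on $\Omega$, with poles at most at $\pm1$.

The full sum $F$ is regular at $\pm1$. Indeed, Proposition \ref{model}(d) applies to every large finite truncation of $U$, so $P(\kappa(u),X(u))$ vanishes at $\pm1$ to order at least
\[ (t/2-t_0)K_2=t_0(p-1)n-a'. \]
This is exactly the order of the pole of the last factor in \eqref{Fxi}. The series for $P$ converges uniformly near $\pm1$. Hence the principal parts of all the $F_\xi$ at $1$ sum to zero, and likewise at $-1$.

\emph{Step 4: the terms with $E>E_0$.} At $u=b$ and $u=u_0$, Lemma \ref{select} and Proposition \ref{bound}, with $A=\rho+c+1$, give
\begin{equation}\label{tail}
v(F_\xi)\ge E/4-C\rho^2-C(1+|j|)\ge\rho
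\end{equation}
when $E_0$ is large. The terms covered by Lemma \ref{far} also have valuation at least $\rho$ at $u_0$.

Let $\sigma=\lceil C\log(E+2)\rceil$ with $C$ large. A pole $K\neq K_2$ of $\psi_\xi$ satisfies $|K-K_2|\le2E+|a|$. So the only possible pole of $F_\xi$ in the disc $v(u\mp1)\ge\sigma$ is its centre. On the boundary of this disc Proposition \ref{bound} applies with $A=\rho+\sigma+C$, and gives
\[ v(F_\xi)\ge E/4-C(\rho+\sigma)^2-C\sigma(1+|j|)\ge\rho. \]
The principal part of $F_\xi$ at $\pm1$ therefore has valuation at least $\rho$ wherever $v(u\mp1)\le\sigma$. Let $\Pi$ be the sum of the two principal parts of $F_0$. By Step 3, $v(\Pi)\ge\rho$ at $b$, at $u_0$ and on the boundary circles of $\Omega$.

\emph{Step 5: conclusion.} On those circles $v(\kappa-K_2)=r$, so Proposition \ref{bound} with $A=1$ gives $v(F_0)\ge-C$. Thus $F_0-\Pi$ is analytic on $\Omega$, with valuation at least $-C$. By the Mittag-Leffler decomposition \cite[Proposition 2.2.6]{FvdP}, it is a constant plus two functions with the same bound, each vanishing at $\infty$ and analytic outside one of the removed discs. At $b$ and $u_0$ these two functions have valuation at least $\rho-C$. With Step 4 this gives
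\[ v(F(u_0)-F(b))\ge\rho-C. \]
For large $\rho$, \eqref{atb} now implies $v(F(u_0))\le C$. So $v(\Psi_j(\kappa_0))\le C(1+|j|)$ for some $j$. By \eqref{tail} we can take $j$ to come from a term with $E\le E_0$. Then $j^2\le4tE_0$, as required.
\end{proof}

\section{Newton polygons}

We keep $\kappa_0$, $x$, $\bar r$ and $\delta$, and now write $K$ for $K^*$. Put $y_1=K/(p+1)$, $y_2=pK/(p+1)$ and
\[ D=\min\bigl(\delta-\bar r,\ (K/2-y_1-1)_+\bigr). \]
Let $G(y)=ty^2/2+D\,T_y(K)$ for $|y-K/2|\ge D$, and extend $G$ linearly across the \emph{near-Steinberg interval} $|y-K/2|\le D$. If $K$ does not exist, let $D=0$ and $G(y)=ty^2/2$.

The function $G$ is convex, with slope $tK/2$ on the near-Steinberg interval. The measure $G''$ is $t\,dy$ outside that interval, plus masses $tD$ at $y_1$ and $y_2$. In the ranges used below, $G'=O(x)$ and $G=O(x^2)$.

\begin{proposition}\label{lower} For $e\le tx$ we have $v(c_e)\ge G(e/t)-Cx$ on $\D(\kappa_0,\bar r+\lceil D\rceil)$.
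\end{proposition}

\begin{proof} Let $|\xi|=e$. Apply Lemma \ref{hodge} on $\D(\kappa_0,\bar r)$ and divide by the zero at $K$. On the smaller disc this gives
\[ v(U_\xi)\ge(1-2/x)(\deg\xi+D\ord_KU_\xi). \]
It suffices to bound the last bracket below by $G(e/t)-Cx$, which is immediate if $D=0$.

Suppose $D>0$, and let $n=O(x)$ satisfy $|n-K/2|\ge D$. Then $D\ell_\xi(K)\le E$ by Lemma \ref{zeros}(c). By \eqref{energy} and Lemma \ref{zeros}(a), the bracket is at least
\[ G(n)+j\bigl(n+D\epsilon_n(K)\bigr)-Cx. \]
If $e/t$ lies outside the near-Steinberg interval, take $n$ within $1$ of $e/t$. Otherwise take $n=\lfloor K/2-D\rfloor$, for which $\epsilon_n(K)=1$ and $n+D=K/2+O(1)$.
\end{proof}

\begin{proposition}\label{upper} Put $\mu=1+\min(J(K+1),\log x)$ if $K$ exists, $K\le x/2$ and $\delta\ge x/\log x$. Put $\mu=1$ otherwise. Then
\[ \NP_{\kappa_0}(ty)\le G(y)+Cx\mu\qquad\text{for }0\le y\le x/(4p+4). \]
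\end{proposition}

\begin{proof} Let $n,r,j$ be as in Proposition \ref{key}. If $\epsilon_n(K)\ne0$, admissibility forces $D=\delta-\bar r$. Lemma \ref{sharp}(a) with $r'=\bar r$ therefore gives
\begin{equation}\label{values}
v(g_r(\kappa_0))=G(n)+O(x),\qquad v(\varphi_r(\kappa_0))=n+D\epsilon_n(K)+O(\log x).
\end{equation}
Hence the point $y=n+j/t$ satisfies
\begin{equation}\label{touch}
\NP_{\kappa_0}(ty)\le G(y)+Cx .
\end{equation}
Let $Y$ consist of $0$ and all these points. Between consecutive points $y'<y''$ of $Y$, convexity of the Newton polygon gives
\begin{equation}\label{chord}
\NP_{\kappa_0}(ty)\le G(y)+Cx+\int_{(y',y'')}\operatorname{dist}(\,\cdot\,,Y)\,G''.
\end{equation}

If $K$ does not exist or $K>x/2$, then all of $[1,x/(2p+2)]$ is admissible. The integral is then $O(\log^2x)$ in the range we need. So assume $K\le x/2$. Every point of $[0,x]$ outside the near-Steinberg interval is within $O(\sqrt x)$ of $Y$. Hence the continuous part of $G''$ contributes $O(x)$ to \eqref{chord}. The points $y_1,y_2$ are within $O(\log x)$ of $Y$, so they contribute $O(D\log x)$. This finishes the proof unless
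\[ D\ge C_4x/\log x\qquad\text{and}\qquad J:=J(K+1)\le\log x, \]
where $C_4$ is a large constant. In that case we find points satisfying \eqref{touch} within $O(1+J)$ of $y_1$ and of $y_2$. Adding them to $Y$ will complete the proof, as $D=O(x)$.

Put $\theta=(K+1)/\log^2(K+1)=O(x/\log^2x)$, $s_1=y_1+\theta$ and $s_2=y_2-\theta$. In weight $K+1$, a $p$-new form has slope $(K-1)/2$. An eigenvalue $a_p$ of $T_p$ gives the two slopes $\alpha=\min(v(a_p),K/2)$ and $K-\alpha$. Also $2\dim S_{K+1}(\Gamma_0(M))=t_0K+O(1)$. By Proposition \ref{model}(e), the function $\NP_K(e)-es_i$ therefore attains its minimum at a vertex
\[ e_i=ty_i+O(1+J)\qquad(i=1,2). \]

Apply Proposition \ref{key} with $K$ in place of $\kappa_0$, to an interval just below $y_1$ if $i=1$, and just above $y_2$ if $i=2$. We obtain $n=y_i+O(\log x)$ with $\epsilon_n(K)=0$, and $r,j=O(1)$ with $v(\Psi_j(K))\le C$. Put $j_i=e_i-tn=O(\log x)$. By the choice of $e_i$, and by \eqref{values} in the weight $K$,
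\[ v(\Psi_{j_i}(K))\le v(\Psi_j(K))+(j_i-j)\bigl(s_i-v(\varphi_r(K))\bigr)\le Cx/\log x. \]

On $\D(K,\bar r+1)$ the functions $g_r$ and $\varphi_r$ have no zeros or poles. By Proposition \ref{bound}, $\Psi_{j_i}$ is analytic there with valuation at least $-C_1\bar r^2$. Thus
\[ v\bigl(\Psi_{j_i}(\kappa_0)-\Psi_{j_i}(K)\bigr)\ge D-1-C_1\bar r^2>v(\Psi_{j_i}(K)) \]
when $C_4$ is large. It follows that
\[ v(c_{e_i}(\kappa_0))\le tn^2/2+j_in+Cx\le G(e_i/t)+Cx. \]
So $e_i/t$ satisfies \eqref{touch}.
\end{proof}

\begin{theorem}\label{main} With $\mu(k,h)$ as in the Introduction, the slopes up to $h\ge2$ are stable modulo $p^m$ at $k$ for all $m\ge Ch\,\mu(k,h)$.
\end{theorem}

\begin{proof} Take $\kappa_0=k-1$, and let $x$ be a large constant multiple of $h$, with $x\ge8h(4p+4)$. The number $\mu$ of Proposition \ref{upper} is $O(\mu(k,h))$. Let $\kappa\in\D(\kappa_0,m)$. For $e\le8th$, Propositions \ref{lower} and \ref{upper} give
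\[ v(c_e(\kappa)-c_e(\kappa_0))\ge G(e/t)-Cx+m-\bar r-\lceil D\rceil>\NP_{\kappa_0}(e). \]
For $e>8th$, Lemma \ref{hodge} gives $v(c_e(\kappa))\ge\frac12(e^2/2t-e/2)>e(h+1)$. Suppose that $s\le h+1$ is rational and is not a slope of $P(\kappa_0,X)$. Then one term of $P$ dominates the others on
\[ \mathcal A_s=\D(\kappa_0,m)\times\{v(X)=-s\}, \]
so $P$ has no zero there.

Let $P_N(\kappa,X)$ be the characteristic series of $U_p$ on overconvergent cusp forms of weight $\kappa+1$ and tame level $\Gamma_0(N)$ (\cite{Col97,Buz07}). For $K\in\cK(\kappa_0,m)$, its slopes less than $K$ are those of $S_{K+1}(\Gamma_0(Np))$, by Coleman's classicality theorem \cite{Col96}.

Every irreducible component of $\{P_N=0\}$ over $\D(\kappa_0,m)$ is defined by a nonconstant Fredholm series (\cite[\S4]{Con99}). So it has points over all but finitely many weights, and in particular over some element of $\cK(\kappa_0,m)$. A neighbourhood of such a point in the component has constant slope and is finite and surjective over a small disc. It thus contains infinitely many classical points. These are zeros of $P$ by Proposition \ref{model}(e). Hence $P$ vanishes on the whole component.

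Consequently $P_N$ has no zero on $\mathcal A_s$. A unit on $\mathcal A_s$ is a constant times a power of $X$ times a function $1+f$ with $|f|<1$. So the number of slopes of $P_N(\kappa,X)$ less than $s$ is independent of $\kappa$. This holds for all but finitely many rational $s\le h+1$. The multiplicity of each slope $\alpha\le h$ is therefore constant on $\D(\kappa_0,m)$, and classicality gives the theorem.
\end{proof}

\section{When is the bound linear?}

\begin{corollary}\label{cor} Let $p$ be any prime, $N$ any level prime to $p$, and $h\ge2$.
\begin{enumerate}
\item[(a)] If $Ch<k<p^{h/\log h}$, the slopes up to $h$ are stable modulo $p^m$ at $k$ for $m\ge Ch$.
\item[(b)] At every weight they are stable modulo $p^m$ for $m\ge Ch\log h$.
\item[(c)] If $J(k)\le B$ for all $k$, then at every weight they are stable modulo $p^m$ for $m\ge C(1+B)h$.
\end{enumerate}
\end{corollary}

\begin{proof} In (a), every $k_0\le Ch$ satisfies $0<k-k_0<p^{h/\log h}$, so $\mu(k,h)=1$. Parts (b) and (c) follow from the definition of $\mu(k,h)$.
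\end{proof}

The hypothesis of (c) allows an error $k/(\log k)^2$ in Gouv\^ea's bound, and boundedly many arbitrary exceptions in each weight. In particular it allows for the CM forms with $a_p=0$, whose number at a fixed level is bounded. It is used only at the two corners $y_1,y_2$ of $G$. There we need a point of $Y$ at bounded distance, and Lemma \ref{select} gives one only at distance $O(\log x)$.

\appendix
\section{Partial divided powers}

\begin{proof}[Proof of Lemma \ref{hodge}] Put $Q=p^r$ and $y=pz$. Let $\mathcal R$ be the ring of series $\sum_ia_iy^i/\lfloor i/Q\rfloor!$, where the $a_i$ are analytic on $\D(a,r)$ and bounded by $1$. Both $p$ and $y^Q$ have divided powers in $\mathcal R$. Hence so does every element of the ideal $(p,y^Q)$ of $\Z_p[[y]]$.

Let $\gamma\in\Sigma$ have lower row $(c,d)$. Then $(1+cz/d)^Q-1$ lies in that ideal, and $(\kappa-a)/Q$ is bounded by $1$. The binomial series shows that $(cz+d)^{\kappa-1}\in\mathcal R$.

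Let $\vartheta(z)=z^p-z$. We have $\gamma z\in\Z_p[[y]]$ and $\vartheta(\gamma z)\in(p,y)$, so $\vartheta(\gamma z)^Q\in(p,y^Q)$. For $l=pl_1+l_0$ with $0\le l_0<p$, put $f_l=z^{l_0}\vartheta^{l_1}$, which is monic of degree $l$. Then $f_l|\gamma\in\lfloor l/pQ\rfloor!\,\mathcal R$. So the coefficient of $z^i$ in $f_l|\gamma$ has valuation at least $\beta(i)+\beta'(l)$, where
\[ \beta(i)=i-v(\lfloor i/Q\rfloor!),\qquad\beta'(l)=v(\lfloor l/pQ\rfloor!). \]
By Legendre's formula, $\beta+\beta'=\lambda_r$.

Write $z^i=\sum_{l\le i}B_{l,i}f_l$. If $i=pi_1+i_0$ with $0\le i_0<p$, then
\[ z^i=\sum_{e}\binom{i_1}{e}\vartheta^{\,i_1-e}z^{i_0+e}. \]
Here $\vartheta^{\,i_1-e}z^{i_0+e}$ is an integral combination of the $f_l$ with $p(i_1-e)\le l\le i-e$. Legendre's formula also gives
\[ v\binom{i_1}{e}\ge v(\lfloor i_1/Q\rfloor!)-v(\lfloor(i_1-e)/Q\rfloor!)-v(\lfloor e/Q\rfloor!), \]
and $v(\lfloor e/Q\rfloor!)\le e/Q$. Therefore
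\[ v(B_{l,i})\ge\beta'(i)-\beta'(l)-(i-l)/Q. \]

By Proposition \ref{model}(a), $U(\kappa)$ is the product of a matrix with entries of valuation at least $\beta(i)+\beta'(l)$ and the direct sum of $t$ copies of $(B_{l,i})$. In the Cauchy--Binet expansion of $U_\xi$, the term indexed by $\eta$ thus has valuation at least
\[ \sum_{\omega\in\xi}\lambda_r(\deg\omega)-(\deg\xi-\deg\eta)/Q. \]
This is the first inequality of the lemma. The second follows from $\lambda_r(i)\ge(1-p^{-r})i$.
\end{proof}

\end{document}
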